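\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}

\title[Exact decay rates in the chiral model of TBG]{Exact decay rates of eigenstates in the chiral model of twisted bilayer graphene}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, throughout the moir\'e cell, the exponential rate at which zero energy states of the chiral model of twisted bilayer graphene decay as the twisting angle tends to $0$. The rate is given by an explicit Dirichlet problem in an equilateral triangle. It vanishes at only finitely many points of the cell, and it is largest exactly on the hexagon of stacking points and at its center. As an application we show that there are infinitely many real magic angles, and we bound their density from below.
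\end{abstract}

\maketitle

\section{Introduction}

In the chiral limit \cite{TKV} of the Bistritzer--MacDonald model \cite{BM} of twisted bilayer graphene, zero energy states are governed by the operator
\begin{equation}\label{eq:D}
D(\alpha)=\begin{pmatrix}2D_{\bar z}&\alpha U(z)\\ \alpha U(-z)&2D_{\bar z}\end{pmatrix},\qquad
U(z)=-iK\sum_{\ell=0}^2\omega^\ell e^{i\langle z,\omega^\ell K\rangle}.
\end{equation}
Here $z=x+iy$, $2D_{\bar z}=\frac1i(\partial_x+i\partial_y)$, $K=\frac43\pi$, $\omega=e^{2\pi i/3}$ and $\langle z,w\rangle=\Re z\bar w$. The parameter $\alpha>0$ is proportional to the reciprocal of the twisting angle. With $\Lambda=\ZZ\oplus\omega\ZZ$ and $\Gamma=3\Lambda$, we study the behaviour as $\alpha\to\infty$ of solutions to
\begin{equation}\label{eq:ef}
(D(\alpha)+k)u=0,\qquad u\in H^1(\CC/\Gamma;\CC^2),\qquad \|u\|_{L^2(\CC/\Gamma)}=1,\qquad k\in\CC .
\end{equation}

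Hitrik and Zworski \cite[Theorem 1]{HZ}, with Tao, proved that $|u|\le C_0e^{-c_0\alpha}$ in some neighbourhood of the hexagon whose vertices are the stacking points $\pm\omega^ji/\sqrt3$. Neither the neighbourhood nor $c_0>0$ is specified there. They also observed numerically that $u$ decays at the center of the hexagon, and they left that case open: the operator is not of principal type there. In this paper we find the exact rate of decay everywhere.

To describe it, let $T$ be the open equilateral triangle with corners $0$ and $v_\pm=e^{\pm i\pi/6}/\sqrt3$. We call $[v_-,v_+]$ its \emph{edge} and $[0,v_\pm]$ its \emph{spokes}. Let $\mathcal G$ be the group generated by the translations in $\Lambda$, the rotation by $\pi/3$ and $z\mapsto\bar z$. The triangles $gT$, $g\in\mathcal G$, tile the plane. Their edges form the hexagon and its translates, and we write $Z$ for the set of all their corners.

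Put $V(z)=U(z)U(-z)$, and let $U(z,w)$, $V(z,w)$ be the entire functions which restrict to $U(z)$, $V(z)$ on $w=\bar z$. As in \cite{HZ}, $q=(\xi_1+i\xi_2)^2-V(z)$ is the determinant of the semiclassical symbol of $D(\alpha)$, and the modulus of the Poisson bracket $\{q,\bar q\}$ on $q^{-1}(0)$ is a function of $z$. For $z$ on an open spoke, let $w_*(z)$ be the first zero of $V(z,\cdot)$ on the half-line $\{s\bar z:s>1\}$. We define $\Phi$ to be the continuous $\mathcal G$-invariant function on $\CC$ which solves
\begin{equation}\label{eq:Phi}
\begin{gathered}
-\Delta\Phi=\frac{|\{q,\bar q\}|_{q^{-1}(0)}|}{8|V|}\ \text{ in }T,\qquad \Phi=0\ \text{ on the edge},\\
\Phi(z)=\tfrac12\int_{\bar z}^{w_*(z)}|V(z,w)|^{\frac12}\,|dw|\ \text{ on the open spokes},
\end{gathered}
\end{equation}
and we put $\Phi_{\max}=\max\Phi$. Section \ref{s:symbol} shows that this definition makes sense. Our main result is

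\begin{theo}\label{t:1}
For every $\varepsilon>0$ there is $\alpha_0$ such that, for $\alpha\ge\alpha_0$ and any $k\in\CC$, every solution of \eqref{eq:ef} satisfies
\begin{align}
|u(z)|&\le e^{-\alpha(\Phi_{\max}-\Phi(z)-\varepsilon)}\quad\text{for all }z\in\CC/\Gamma,\label{eq:up}\\
|u(z)|&\ge e^{-\alpha(\Phi_{\max}-\Phi(z)+\varepsilon)}\quad\text{outside a set of measure at most }\varepsilon.\label{eq:low}
\end{align}
The function $\Phi$ is non-negative and vanishes exactly on the hexagon, at its center, and on their translates. It equals $\Phi_{\max}$ at only finitely many points of $\CC/\Lambda$.
\end{theo}

\noindent{\bf Remarks.} 1. It follows that for every non-empty open set $\Omega$,
\[
\alpha^{-1}\log\|u\|_{L^2(\Omega)}\longrightarrow\sup_\Omega\Phi-\Phi_{\max}.
\]
So the classically forbidden region is the complement of a finite set. The center is forbidden, and the decay there is exactly as fast as on the hexagon. An exceptional set is needed in \eqref{eq:low} because $u$ can vanish.

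\noindent 2. Concentration at isolated points was seen numerically by Navarro-Labastida and Naumis \cite{NN1,NN2}, who find six points in each cell. We do not determine the number of maxima of $\Phi$.

\noindent 3. The theorem of \cite{HZ} needs the equation only near the hexagon. Theorem \ref{t:1} uses it on the whole torus.

\medskip

A value of $\alpha$ is \emph{magic} if \eqref{eq:ef} has a solution for every $k$. The magic values form a discrete set $\mathcal A$ \cite{BEWZ}, and each has a finite multiplicity $m(\alpha)$, recalled in \S\ref{s:sym}. The first positive one was shown to exist in \cite{WL}. In \cite{BHZ1} it was shown to be simple, and it was proved that there are infinitely many \emph{complex} magic $\alpha$. Numerically the positive ones satisfy $\alpha_{j+1}-\alpha_j\approx1.515$ \cite{TKV,BEWZ}, and proving such a rule is Open Problem 1 of \cite{Zw}. Heuristic arguments appear in \cite{RGMN,NN1}, and for a scalar model in \cite{DZZ}. We know of no earlier proof that there are infinitely many real magic $\alpha$. The proof of Theorem \ref{t:1} leads to one.

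\begin{theo}\label{t:2}
Let
\begin{equation}\label{eq:mu}
\mu:=\int_{[v_-,v_+]}\big(|V|^{\frac12}+\partial_x\Phi\big)\,dy,
\end{equation}
with the derivative taken from inside $T$. Then $\mu>0$, and uniformly for $0\le R_1<R_2$,
\[
\sum_{\alpha\in\mathcal A\cap(R_1,R_2)}m(\alpha)\ \ge\ \frac\mu\pi(R_2-R_1)-o(R_2),\qquad R_2\to\infty .
\]
In particular there are infinitely many positive magic values $\alpha_1<\alpha_2<\cdots$, and $\alpha_{j+1}/\alpha_j\to1$.
\end{theo}

A rough numerical evaluation of the equivalent formula \eqref{eq:mu2} gives $\pi/\mu\approx1.51$. That evaluation is not rigorous and is not used below. It suggests that $\alpha_{j+1}-\alpha_j\to\pi/\mu$, which we do \emph{not} prove.

We now describe the plan of the paper. In \S\ref{s:red} we replace $\bar z$ by an independent variable $w$. This turns $D(\alpha)u=0$ into an ordinary differential equation in $w$ with a holomorphic parameter $z$. In \S\ref{s:symbol} we show that, for $z\in T$, the WKB method applies along the whole half-line $\bar z+[0,\infty)$, and we study $\Phi$. The solutions decaying along that half-line form a line $\mathcal L_T(z)\subset\CC^2$. The main step, in \S\ref{s:wkb}, is to show that away from $Z$ the logarithm of
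\begin{equation}\label{eq:N}
\mathcal N:=|u|\,e^{-\alpha\Phi}+\dist(u,\mathcal L_T)\,e^{\alpha\Phi}
\end{equation}
is subharmonic up to a bounded error. The boundary conditions in \eqref{eq:Phi} are the ones which make this true across the sides of the triangles. Any limit of $\alpha^{-1}\log\mathcal N$ is then subharmonic and bounded above off a discrete set, so it is constant. This gives Theorem \ref{t:1} in \S\ref{s:pr1}, and it requires no local model at the degenerate points. In \S\ref{s:pr2} we obtain Theorem \ref{t:2} by computing a winding number along the edge.

The idea of proving decay by comparison with subharmonic functions comes from \cite{HZ}, where it is attributed to Kashiwara. The WKB construction is classical \cite{Fe}. The choice of $\Phi$ is modelled on the equilibrium problems in the asymptotic theory of orthogonal polynomials \cite{GR,DKMVZ}. The link between magic angles and zeros of protected states goes back to \cite{TKV}; see also \cite{BHZ2,DZZ}.

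\section{Reduction to an ordinary differential equation}\label{s:red}

\subsection{Symmetries and protected states}\label{s:sym}
If $u$ satisfies \eqref{eq:ef}, then $e^{i\langle z,k\rangle}u$ has the same modulus and is annihilated by $D(\alpha)$. From now on a \emph{solution} is a function $u:\CC\to\CC^2$ with $D(\alpha)u=0$. A \emph{Bloch solution} is a non-zero solution on which translations by $\Gamma$ act by a unitary character.

For real $\alpha$ the following maps preserve solutions:
\begin{gather*}
L_\gamma u=\big(e^{i\langle\gamma,K\rangle}u_1,\,e^{-i\langle\gamma,K\rangle}u_2\big)(z+\gamma),\quad\gamma\in\Lambda,\qquad u\mapsto u(\omega z),\\
\mathscr Eu=(u_2,-u_1)(-z),\qquad \mathscr Qu=(\bar u_1,-\bar u_2)(-\bar z).
\end{gather*}
So for each $g\in\mathcal G$ there is a constant unitary or antiunitary map $C_g$ such that $u\mapsto C_gu\circ g$ preserves solutions.

We say that $u$ has \emph{momentum} $k$ if $L_\gamma u=e^{i\langle\gamma,k\rangle}u$ for all $\gamma\in\Lambda$. Every Bloch solution $u$ is a sum of at most nine solutions with definite momenta, and each of these is an average of unimodular multiples of the $L_\gamma u$. The multiplicity $m(\alpha)$ is the minimum over $k$ of the dimension of the space of solutions with momentum $k$. If $m(\alpha)>0$ then $\alpha\in\mathcal A$.

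We use the existence of protected states (\cite{BEWZ,BHZ2}; see \cite[Theorem 1]{Zw}): there is a holomorphic family $\alpha\mapsto u^K(\alpha)$ of non-zero solutions with momentum $K$, such that $u^K(\omega z)=u^K(z)$ and $u^K(0)\equiv(1,0)$. For real $\alpha$ the map $\mathscr Q$ preserves these properties. Replacing $u^K$ by $u^K+\mathscr Qu^K$ and dividing out isolated zeros in $\alpha$, we may assume that $u^K\not\equiv0$ is real analytic in $\alpha\in\RR$ and that $\mathscr Qu^K=u^K$.

The Wronskian $u\wedge u'=u_1u_2'-u_2u_1'$ of two solutions is entire. If they have momenta $k$ and $k'$, it is bounded, hence constant, and it vanishes unless $k+k'\in\Lambda^*$, the dual lattice. Since $\mathscr Eu^K$ has momentum $-K$ and $2K\notin\Lambda^*$, we conclude:
\begin{equation}\label{eq:par}
u\text{ has a definite momentum}\ \Longrightarrow\ u\wedge u^K\equiv0\ \text{ or }\ u\wedge\mathscr Eu^K\equiv0 .
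\end{equation}

\subsection{The complexified equation}
Consider
\begin{equation}\label{eq:ode}
\partial_w\Psi=\alpha A(z,w)\Psi,\qquad A=-\frac i2\begin{pmatrix}0&U(z,w)\\U(-z,-w)&0\end{pmatrix}.
\end{equation}
Each $g\in\mathcal G$ acts on this equation through $C_g$ and $(z,w)\mapsto(g(z),\overline{g(\bar w)})$.

Fix $z_0$ and let $M(z,w)$ be the fundamental matrix of \eqref{eq:ode} with $M(z,\bar z_0)=I$. It is entire, and the solutions of $D(\alpha)u=0$ are exactly
\begin{equation}\label{eq:Mf}
u(z)=M(z,\bar z)f(z),\qquad f:\CC\to\CC^2\text{ entire}.
\end{equation}
The order of a zero of $u$ is defined as that of $f$. For $|z-z_0|,|w-\bar z_0|\le1$ we have $\|M(z,w)^{\pm1}\|\le e^{C\alpha|w-\bar z_0|}$, with $C$ independent of $z_0$. Hence
\begin{equation}\label{eq:mean}
|u(z_0)|\le\frac{e^{C\alpha\rho}}{2\pi}\int_0^{2\pi}|u(z_0+\rho e^{i\theta})|\,d\theta,\qquad0<\rho\le1 .
\end{equation}
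Averaging over $\rho\le1/\alpha$ gives $\sup|u|\le C\alpha\|u\|_{L^2(\CC/\Gamma)}$ for Bloch solutions. So in Theorem \ref{t:1} we may normalize by $\sup|u|=1$.

We use the variables
\[
\sigma=a+ib=\tfrac\pi{\sqrt3}(w-z),\qquad\vartheta=\pi(z+w)=2\pi z+\sqrt3\,\sigma .
\]
By \eqref{eq:D}, the entries of $A$ are $A_{12}=\frac K2e^{-i\vartheta/3}F_+$ and $A_{21}=\frac K2e^{i\vartheta/3}F_-$, where
\begin{equation}\label{eq:F}
F_\pm=2\cosh(\sigma\pm\tfrac{i\pi}3)-e^{\pm i\vartheta}.
\end{equation}
The eigenvalues of $A$ are $\pm\lambda$, where
\[
\lambda=\tfrac K2\sqrt W,\qquad W=F_+F_-=-V/K^2 .
\]
We take the principal root when $W\notin(-\infty,0]$. We also note that $W(\bar z,\bar w)=\overline{W(z,w)}$.

\subsection{Bracket computations}
For $w=\bar z$ we have $F_\pm=2\cos(b\pm\frac\pi3)-e^{\pm2\pi ix}$, with $b=-2\pi y/\sqrt3$. If $0<x<\frac12$, the imaginary parts of $F_\pm$ have opposite signs. On the open edge both factors are positive. Therefore
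\begin{equation}\label{eq:diag}
W(z,\bar z)\notin(-\infty,0],\qquad z\in\overline T\setminus Z,
\end{equation}
and near that set we can define $B(z):=4\Re\partial_z\lambda(z,\bar z)$.

\begin{lemm}\label{l:B}
In $T$ we have $B=|\{q,\bar q\}|_{q^{-1}(0)}|/(8|V|)>0$.
\end{lemm}

\begin{proof}
On $q^{-1}(0)$ we have $\{q,\bar q\}=\pm8i\Im(\overline{V^{1/2}}\,\partial_zV)$, see \cite[\S2.3]{HZ}. Since $V=-4\lambda^2$, this gives $|\{q,\bar q\}|=8|V||B|$. It remains to find the sign of $B$.

Put $\xi_\ell=\frac{4\pi}{\sqrt3}\Im(\bar\omega^\ell z)$, so that $\xi_0+\xi_1+\xi_2=0$, and let $P=\sum\bar\omega^\ell\cos\xi_\ell$ and $Q=\sum\omega^\ell\sin\xi_\ell$. For $w=\bar z$ we have $W=2P$ and $\partial_zW=\frac{4\pi i}{\sqrt3}Q$. Using $\sin\xi_1\sin\xi_2=\cos\xi_1\cos\xi_2-\cos\xi_0$ and its cyclic permutations, we find
\[
Q^2=\tfrac13\bar P^2-\Big(2+\tfrac43\sum\cos\xi_\ell\Big)P .
\]
If $B(z)=0$ then $Q^2\bar P$ is real, so $P^3$ is real, and two of the numbers $\cos\xi_\ell$ coincide. That happens only on the mirror lines of $\mathcal G$, and the only one meeting $T$ is $\RR$. There $B(x)=4\pi K\cos\pi x>0$. Since $T$ is connected, $B>0$ in $T$.
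\end{proof}

\section{Analysis of the principal symbol}\label{s:symbol}

\subsection{Progressive half-lines}
Let
\[
\mathcal D=\{(z,w):\ |b|<\tfrac\pi2,\ \ W(z,w+\tau)\notin(-\infty,0]\text{ for all }\tau\ge0\}.
\]
From \eqref{eq:F},
\begin{equation}\label{eq:inf}
F_\pm=e^{\sigma\pm i\pi/3}(1+\epsilon_\pm),\qquad|\epsilon_\pm|\le e^{-2a}+e^{|\Im\vartheta|-a}.
\end{equation}
Since $b$ and $\Im\vartheta$ do not change along the half-lines $w+\tau$, the set $\mathcal D$ is open. Moreover
\begin{equation}\label{eq:far}
|b|\le\tfrac\pi3,\quad a-|\Im\vartheta|\ge\tfrac\pi{\sqrt3}\quad\Longrightarrow\quad W\notin(-\infty,0],
\end{equation}
because then $|\epsilon_\pm|<\frac12$ and $|\arg(1+\epsilon_\pm)|<\frac\pi6$.

Let $z=te^{-i\pi/6}$, $0<t<1/\sqrt3$, be a point of the lower spoke. Write $w=se^{i\pi/6}+\tau$ with $s,\tau$ real, and put
\[
p=\tfrac\pi{\sqrt3}(s+t),\qquad\eta=\tfrac\pi{\sqrt3}\tau,\qquad a_0=\tfrac\pi2(s-t)=\tfrac{\sqrt3}2p-\pi t .
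\]
Then $\sigma=a_0+\eta+\frac i2p$ and $\vartheta=\frac32p+\sqrt3\eta+ia_0$. For $\tau=0$, \eqref{eq:F} gives
\begin{equation}\label{eq:ray}
e^{i\pi/3}W=\big(e^{2\pi t}\chi(-p)-1\big)\big(1-e^{-2\pi t}\chi(p)\big),\qquad\chi(p):=2e^{\sqrt3p}\cos(p+\tfrac\pi3),
\end{equation}
where the first factor is a non-zero multiple of $F_+$.

We have $\chi(0)=1$ and $\chi'(p)=-4e^{\sqrt3p}\sin p$. So for $0\le p\le\frac23\pi$ the second factor in \eqref{eq:ray} is positive and the first is decreasing. The first factor is positive at $s=t$ and negative at $p=\frac23\pi$. It therefore has exactly one zero $p_*(t)$, which is simple. This is the point $w_*(z)$ in \eqref{eq:Phi}. As $t$ runs over $(0,1/\sqrt3)$, $p_*(t)$ increases from $0$ to $\frac23\pi$.

\begin{lemm}\label{l:prog}
{\rm(i)} For $z$ on the open lower spoke, $(z,w)\in\mathcal D$ for all $w\ne w_*(z)$ in the half-strip $\{0<p<\frac23\pi,\ \tau\ge0\}$.

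{\rm(ii)} For $z\in\overline T\setminus Z$ we have $(z,\bar z)\in\mathcal D$.
\end{lemm}

\begin{proof}
We use the following consequence of the argument principle and the open mapping theorem. If a non-constant holomorphic function takes no negative value on the boundary of a compact polygon, then it takes no value in $(-\infty,0]$ in the interior.

(i) Truncate the half-strip far to the right, where \eqref{eq:far} applies. On the left side $W\in e^{-i\pi/3}\RR$ by \eqref{eq:ray}, and $W$ vanishes there only at $w_*$. It remains to exclude negative values on the top and the bottom.

On the top, $p=\frac23\pi$ and $a=a_0+\eta\ge a_0>0$. For $\sqrt3\eta\ge\pi$ we use \eqref{eq:far}. For $0\le\sqrt3\eta\le\pi$,
\[
\Im F_+=\sqrt3\sinh a+e^{-a_0}\sin\sqrt3\eta>0,\qquad F_-=2\cosh a+e^{a_0-i\sqrt3\eta}.
\]
So $\arg F_+\in(0,\pi)$ and $\arg F_-\in(-\frac\pi2,0]$, and $W$ is not negative.

On the bottom, $p=0$ and $\sigma=a=\eta-\pi t$. Write $2\cosh(a\pm\frac{i\pi}3)=Re^{\pm i\theta(a)}$, where
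\[
R^2=2\cosh2a-1\ge\max(1,\tfrac34e^{2a}),\quad\theta(a)=\arctan(\sqrt3\tanh a),\quad\theta'=\sqrt3/R^2 .
\]
Then $W=R^2+1-2R\cos(X-i\pi t)$ with $X=\sqrt3\eta-\theta(a)$. If $W<0$, then $X\in2\pi\ZZ$ and $R<e^{\pi t}$. The last inequality gives $a<a_1:=\frac\pi{\sqrt3}+\frac12\log\frac43$. But $X=\sqrt3\pi t+\sqrt3a-\theta(a)$ increases with $\eta$ and is positive at $\eta=0$. At $a=a_1$ it is less than $\pi+(\pi+\frac14)-\frac\pi4<2\pi$. So $0<X<2\pi$, a contradiction.

(ii) Consider the points $(z,\bar z+\tau)$ with $z\in\overline T$ and $\tau\ge0$. At these points $\vartheta=2\pi x+\sqrt3a$ is real. For fixed $\vartheta>0$ they form the polygon
\[
\{\sigma:\ a\ge0,\ \ 3|b|\le\vartheta-\sqrt3a\le\pi\},
\]
on which $W$ is holomorphic in $\sigma$. On its boundary either $\tau=0$ or $z\in\partial T$. For $\tau=0$ we have \eqref{eq:diag}, or $W=0$ at a corner of $T$. For $z$ on an open spoke we have (i) and its complex conjugate. For $z=0$ we have $W=|F_+|^2\ge0$. Finally, let $z$ be on the closed edge, so that $\vartheta=\pi+\sqrt3a$. If $0<\sqrt3a<\pi$, then
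\[
\pm\Im F_\pm=2\sinh a\,\sin(\tfrac\pi3\pm b)+\sin\sqrt3a>0,
\]
and if $\sqrt3a\ge\pi$ we use \eqref{eq:far}. Thus $W$ is never negative on the boundary, and it vanishes there only if $z\in Z$. This proves (ii).
\end{proof}

\subsection{The action}
Let $T^-=T\cap\{y<0\}$.

\begin{lemm}\label{l:S}
The simple zero $w_*(z)$ continues holomorphically from the lower spoke to a neighbourhood of $\overline{T^-}\setminus Z$. The function
\[
S(z):=\int_{\bar z}^{w_*(z)}\lambda(z,w)\,dw,
\]
with $\lambda$ continued along the segment from $\bar z$, is real analytic near $\overline{T^-}\setminus Z$ and satisfies $\partial_{\bar z}S=-\lambda(z,\bar z)$. It tends to $0$ at $0$ and at $v_-$. On the spoke it equals the boundary value in \eqref{eq:Phi}, and on the edge $\Re S=0$. Finally,
\begin{equation}\label{eq:mono}
-\partial_y\Re S=\partial_x\Im S>0\qquad\text{on }(0,\tfrac12).
\end{equation}
\end{lemm}

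\begin{proof}
Write $W=(1-\zeta_+)(1-\zeta_-)$ with $\zeta_\pm=2\cosh(\sigma\pm\frac{i\pi}3)e^{\mp i\vartheta}$. We work in the rectangle $\mathcal R=\{0\le a\le\frac12,\ 0\le b\le\frac\pi3\}$, with $0<x\le\frac12$.

In $\mathcal R$ the argument of $\cosh(\sigma-\frac{i\pi}3)$ lies in $[-\theta(a),0]\subset[-\sqrt3a,0]$. Hence $\arg\zeta_-\in[2\pi x,2\pi x+\frac{\sqrt3}2]$, and $\zeta_-\ne1$.

Next, $\zeta_+=e^{2\pi i(\varphi(\sigma)-z)}$, where
\[
2\pi\varphi(\sigma):=-i\log\big(2\cosh(\sigma+\tfrac{i\pi}3)\big)-\sqrt3\sigma,\qquad\sigma\in\mathcal R\setminus\{\tfrac{i\pi}6\},
\]
and the argument of the hyperbolic cosine is taken in $[0,\pi]$. Since $-\frac12<\Re\varphi\le\frac12$, we have $\zeta_+=1$ exactly when $\varphi(\sigma)=z$. For $a>0$ we have $2\pi\Im\varphi'=-\Re\tanh(\sigma+\frac{i\pi}3)<0$. For $a=0$, $e^{2\pi i\varphi(ib)}=\chi(b)$ is strictly decreasing. Integrating $\varphi'$ along segments, we see that $\varphi$ is injective. Also $\varphi'\ne0$ for $\sigma\ne0$.

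The points $w_*(z)$, for $z$ on the spoke, trace the arc $\sigma=\frac12\log(2\cos(p-\frac\pi3))+\frac i2p$, $0<p<\frac23\pi$. This arc lies in $\mathcal R$ and joins $0$ to $\frac{i\pi}3$, and $\varphi$ maps it onto the spoke. Further, $\varphi$ maps $[0,\frac{i\pi}6)$ onto $i[0,\infty)$ and $(\frac{i\pi}6,\frac{i\pi}3]$ onto $v_-+i[0,\infty)$. So $\varphi$ maps the region between the arc and the imaginary axis onto $\{0<x<\frac12,\ y>-x/\sqrt3\}$, which contains $T^-$.

It follows that for $z\in\overline{T^-}\setminus\{0\}$ the function $W(z,\cdot)$ has exactly one zero in $\mathcal R$. It is the simple zero $\sigma_*=\varphi^{-1}(z)$, and it defines $w_*(z)$. The point $w=\bar z$ corresponds to $\sigma=-2\pi iy/\sqrt3\in\mathcal R$. Hence $S$ is well defined and real analytic, and $\partial_{\bar z}S=-\lambda$. As $z$ tends to $0$ or $v_-$, the segment of integration shrinks to a point.

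On the spoke, \eqref{eq:ray} shows that $\lambda\,dw>0$ along the segment. For $z$ on the edge the segment lies in $\{a=0\}$. There $W$ is real, hence positive by \eqref{eq:diag}, while $dw$ is imaginary. So $\Re S=0$.

Now let $z=x\in(0,\frac12)$, so that $\sigma_*=a_*+ib_*$ with $a_*,b_*>0$. The equality in \eqref{eq:mono} holds because $\partial_{\bar z}S$ is real. Since $\lambda$ vanishes at $w_*$,
\[
\partial_xS=\int_x^{w_*}(\partial_z+\partial_w)\lambda\,dw,\qquad(\partial_z+\partial_w)\lambda=\frac{i\pi K}2\,\frac{\zeta_+-\zeta_-}{\sqrt W}.
\]
We integrate along $[0,a_*]\cup[a_*,\sigma_*]$ in the $\sigma$-plane. On the first piece $\zeta_-=\bar\zeta_+$, so its contribution is real.

On the second piece, $\arg\zeta_+$ and $\arg\zeta_-$ increase strictly with $b$, because $\Re\tanh(\sigma\pm\frac{i\pi}3)>0$. We choose the branches so that $\arg\zeta_+=0$ at $b_*$ and
\[
\arg\zeta_++\arg\zeta_-=\arg(2\cosh2\sigma-1)\in[0,\pi).
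\]
This sum vanishes at $b=0$. So $\arg\zeta_-$ is positive at $b=0$ and less than $\pi$ at $b_*$. Therefore
\[
-\pi<\arg\zeta_+<0<\arg\zeta_-<\pi,\qquad0\le b<b_* .
\]
With principal roots, $Y:=\sqrt{1-\zeta_+}/\sqrt{1-\zeta_-}$ then has positive imaginary part. Also $(\zeta_+-\zeta_-)/\sqrt W=Y^{-1}-Y$ and $dw=\frac{i\sqrt3}\pi db$. We conclude that
\[
\partial_x\Im S=\frac{\sqrt3K}2\int_0^{b_*}\Im(Y-Y^{-1})\,db>0 .\qedhere
\]
\end{proof}

\subsection{The weight}
By Lemma \ref{l:S} the boundary data in \eqref{eq:Phi} are continuous. Let $\Theta$ be the Cauchy transform of the bounded function $\mathbf 1_T\lambda(z,\bar z)$. It is continuous, and by Lemma \ref{l:B} the equation in \eqref{eq:Phi} says that $\Phi+\Re\Theta$ is harmonic in $T$. So \eqref{eq:Phi} has a unique solution in $C(\overline T)$. It is even in $y$, and hence extends to a continuous $\mathcal G$-invariant function.

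Define $E:=\Phi-\Re S$ on $\overline{T^-}$, and extend it to $\overline T$ as an even function of $y$.

\begin{prop}\label{p:Phi}
{\rm(i)} $E$ is the Green potential in $T$ of the positive measure $2\,\partial_x\Im S\,dx$ on $(0,\frac12)$. In particular $E>0$ in $T$.

{\rm(ii)} $\Phi|_T$ extends to a solution $\Phi_T$ of $-\Delta\Phi_T=B$ in a neighbourhood of $\overline T\setminus Z$. Define $\Phi_{gT}=\Phi_T\circ g^{-1}$. If $T'$ is the neighbour of $T$ across the edge, then $\Phi_{T'}=-\Phi_T$ near the open edge. If it is the neighbour across the lower spoke, then near the open spoke $\Phi_T+\Phi_{T'}=2\Re S$, and there $\Phi_T-\Phi_{T'}=2E$ on $\overline T$.

{\rm(iii)} In $\overline T$, $\Phi$ vanishes on the edge and at $0$, and it is positive elsewhere. It attains its maximum at finitely many points.
\end{prop}

\begin{proof}
(i) Since $\partial_{\bar z}S=-\lambda$, we have $-\Delta\Re S=B$. So $E$ is harmonic in $T\setminus\RR$. It is continuous on $\overline T$ and vanishes on $\partial T$. On $(0,\frac12)$ we have $\partial_y\Phi=0$, so by \eqref{eq:mono} the derivative $\partial_yE$ taken from below equals $\partial_x\Im S$. Hence $-\Delta E$ is the stated measure, and (i) follows from the Riesz decomposition.

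(ii) We have $\lambda(1-\bar z,1-\bar w)=\overline{\lambda(z,w)}$ near the edge, so $B$ is odd under reflection in the edge. The odd extension of $\Phi$ therefore solves the equation there. Reflection in the spoke takes $\lambda\,dw$ to its conjugate, so $\Re S$ is even under it. The harmonic function $E$ vanishes on the spoke and so has an odd extension. Thus $\Phi_T=\Re S+E$ and $\Phi_{T'}=\Re S-E$.

(iii) The first statement follows from $B>0$ and the minimum principle. On an open spoke the inward normal derivative of $\Phi$ equals that of $E$, which is positive by Hopf's lemma. So the set $\mathcal M$ of maxima is a compact subset of $T$.

In $T$ the function $\Phi$ is real analytic and $\Delta\Phi\ne0$. Near any of its points, $\mathcal M$ therefore lies on a smooth analytic curve $\{\partial_x\Phi=0\}$ or $\{\partial_y\Phi=0\}$, and it is either discrete there or the whole curve. If $\mathcal M$ were infinite, its non-isolated points would form a compact one-dimensional manifold, which contains a Jordan curve. Inside that curve $\Phi>\Phi_{\max}$ by the minimum principle, which is impossible.
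\end{proof}

\section{WKB solutions and subharmonic functions}\label{s:wkb}

In this section $\alpha$ is large. We write $X\asymp Y$ if $C^{-1}Y\le X\le CY$, where $C$ is locally uniform and does not depend on $\alpha$ or $u$.

On $\mathcal D$ put $r=\lambda/A_{12}$. Then $(1,\pm r)$ are eigenvectors of $A$ with eigenvalues $\pm\lambda$.

\begin{lemm}\label{l:wkb}
On any open $\mathcal O\Subset\mathcal D$ there is, for large $\alpha$, a holomorphic vector function $\nu$ with
\begin{equation}\label{eq:nu}
\nu=(1,-r)+O(\alpha^{-1}),\qquad(\partial_w-\alpha A)\nu=(\alpha\lambda+O(1))\,\nu,
\end{equation}
where $O(1)$ is a scalar function. The vector $\nu(z,w)$ spans the space of values at $w$ of the solutions of \eqref{eq:ode} which tend to $0$ along $w+[0,\infty)$.

Near each point of $\mathcal D$ there is also a holomorphic $\tilde\nu$ satisfying \eqref{eq:nu} with $(\lambda,r)$ replaced by $(-\lambda,-r)$.
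\end{lemm}

\begin{proof}
Let $\mathcal O^+$ be the union of the half-lines $(z,w+\tau)$, $\tau\ge0$, starting in $\mathcal O$. By \eqref{eq:inf} and the definition of $\mathcal D$, on $\mathcal O^+$ we have $\Re\lambda\ge c_0>0$, and $r$, $1/r$ and $\kappa:=\partial_wr/(2r)$ are bounded.

Put $\nu=(1,-r)+\beta\,(1,r)$. A direct computation shows that $(\partial_w-\alpha A)\nu=(\alpha\lambda+\kappa(1-\beta))\nu$ provided that
\[
\partial_w\beta=2\alpha\lambda\beta+\kappa(1-\beta^2).
\]
We solve this in the form
\[
\beta(z,w)=-\int_0^\infty\exp\Big(-2\alpha\int_0^\tau\lambda(z,w+\tau')\,d\tau'\Big)\,[\kappa(1-\beta^2)](z,w+\tau)\,d\tau .
\]
For large $\alpha$ the right-hand side is a contraction of the unit ball of bounded holomorphic functions on $\mathcal O^+$. Its fixed point is $O(\alpha^{-1})$.

The function $\exp(-\int(\alpha\lambda+\kappa(1-\beta))\,dw)\,\nu$ solves \eqref{eq:ode} and tends to $0$ along the half-line. Any two such solutions are proportional, because their Wronskian is constant.

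To construct $\tilde\nu$ near $(z_0,w_0)$, change the signs of $\lambda$ and $r$ and impose $\beta=0$ at $w=w_0-\epsilon$, with $\epsilon>0$ small. Integrate along segments in a thin sector which has that vertex and contains $w_0$. The kernel again decays at a rate proportional to $\alpha$, and the same contraction argument applies.
\end{proof}

Every triangle of the tiling is uniquely of the form $T'=\epsilon T+\gamma$ with $\epsilon^6=1$ and $\gamma\in\Lambda$. Let $\mathcal L_{T'}(z)$ be the space of values at $w=\bar z$ of the solutions of \eqref{eq:ode} which tend to $0$ along $\bar z+\bar\epsilon[0,\infty)$. The symmetries permute these spaces.

By Lemmas \ref{l:prog} and \ref{l:wkb}, for $z$ near $\overline{T'}\setminus Z$ the space $\mathcal L_{T'}(z)$ is a line. It is spanned by a symmetric image $\nu_{T'}$ of $\nu$. This vector satisfies the analogue of \eqref{eq:nu} for the branch $\lambda_{T'}$ of $\lambda$ with $\Re(\bar\epsilon\lambda_{T'})>0$.

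\begin{lemm}\label{l:wr}
If $T'$ is a neighbour of $T$, then near their common open side
\[
|\nu_T\wedge\nu_{T'}|(z,\bar z)\asymp e^{-\alpha(\Phi_T+\Phi_{T'})}.
\]
\end{lemm}

\begin{proof}
Across the edge $\epsilon=-1$, so $\lambda_{T'}=-\lambda$. The two vectors are then close to eigenvectors with distinct eigenvalues, and both sides are $\asymp1$.

By symmetry it remains to consider a point $z_0$ of the open lower spoke. Choose $w_1$ on the line $e^{i\pi/6}\RR$, slightly beyond $w_*(z_0)$. Let $\ell$ be the path from $\bar z_0$ to $w_1$ which follows this line and avoids $w_*(z_0)$ by a small half-circle in the half-strip of Lemma \ref{l:prog}(i). Let $\ell'$ be its mirror image in the line. By that lemma $\nu_T$ is defined near $\{z_0\}\times\ell$, and by symmetry $\nu_{T'}$ is defined near $\{z_0\}\times\ell'$. For $z$ near $z_0$ we prolong both paths by the segment $[\bar z,\bar z_0]$.

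On the line, the mirror symmetry gives $e^{i\pi/6}\lambda_{T'}=\overline{e^{i\pi/6}\lambda}$. By \eqref{eq:ray}, $\lambda_{T'}=\lambda$ at $\bar z_0$ and $\lambda_{T'}=-\lambda$ at $w_1$.

Let $\Psi$ and $\Psi'$ be the solutions of \eqref{eq:ode} equal to $\nu_T$ and $\nu_{T'}$ at $w_1$. Their Wronskian is independent of $w$, and its modulus is $\asymp1$. By \eqref{eq:nu},
\[
\Psi(z,\bar z)=e^{\alpha\int_\ell\lambda\,dw+O(1)}\nu_T(z,\bar z),\qquad\Psi'(z,\bar z)=e^{\alpha\int_{\ell'}\lambda_{T'}dw+O(1)}\nu_{T'}(z,\bar z).
\]
The path $\ell$ followed by the reverse of $\ell'$ goes once around the simple zero $w_*(z)$, and along it $\lambda$ continues to $-\lambda_{T'}$. So the two integrals add up to $2S(z)$. Proposition \ref{p:Phi}(ii) completes the proof.
\end{proof}

For a solution $u$ put $\delta_T(z)=\dist(u(z),\mathcal L_T(z))$, and similarly for the other triangles. In each triangle define $\mathcal N$ by \eqref{eq:N}, using that triangle's line. On a common side either choice may be used. The following is the main step of the proof. By symmetry it holds for every triangle.

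\begin{prop}\label{p:loc}
Each $z_0\in\overline T\setminus Z$ is the center of a disc $O$, independent of $\alpha$, with the following property. For large $\alpha$ and every solution $u$ there are holomorphic functions $f_1,f_2$ on $O$ such that:

{\rm(a)} $|f_1|\asymp\delta_Te^{\alpha\Phi_T}$ in $O$. If $z_0$ lies on the side shared with $T'$, then $|f_2|\asymp\delta_{T'}e^{\alpha\Phi_{T'}}$ in $O$.

{\rm(b)} For a continuous function $H$ which is independent of $\alpha$ and positive in $O\cap T$,
\[
|u|e^{-\alpha\Phi}+e^{-\alpha H}|f_1|\ \asymp\ |f_2|+e^{-\alpha H}|f_1|\qquad\text{in }O\cap\overline T.
\]

{\rm(c)} $\mathcal N\asymp|f_1|+|f_2|$ in $O$.
\end{prop}

\begin{proof}
Let $G(z)=u(z)\wedge\nu(z,\bar z)$, so that $|G|\asymp\delta_T$. Since $A$ has trace zero, \eqref{eq:nu} gives $\partial_{\bar z}G=(\alpha\lambda+O(1))G$.

Because $-\Delta\Phi_T=4\Re\partial_z\lambda$, there is a smooth function $\Xi$ near $z_0$ with
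\begin{equation}\label{eq:Xi}
\partial_{\bar z}\Xi=\lambda(z,\bar z),\qquad\Re\Xi=-\Phi_T .
\end{equation}
Indeed, the real part of any solution of the first equation differs from $-\Phi_T$ by a harmonic function. Removing the $O(1)$ term with a Cauchy transform, we obtain
\begin{equation}\label{eq:G}
G=f_1\,e^{\alpha\Xi+s},\qquad f_1\text{ holomorphic},\quad s\text{ continuous},\quad s=O(1).
\end{equation}

If $z_0\in\partial T$, let $(\nu',\Phi')=(\nu_{T'},\Phi_{T'})$. If $z_0\in T$, let $(\nu',\Phi')=(\tilde\nu,-\Phi)$. Put $\delta'=\dist(u,\CC\nu')$. The same argument gives a holomorphic $f_2$ with $|f_2|\asymp\delta'e^{\alpha\Phi'}$. This proves (a).

Let $\mathbf n,\mathbf n'$ be unit vectors along $\nu,\nu'$. In all cases $|\mathbf n\wedge\mathbf n'|\asymp e^{-\alpha(\Phi_T+\Phi')}$, by Lemma \ref{l:wr} or by \eqref{eq:nu}. The identity $(\mathbf n\wedge\mathbf n')u+(\mathbf n'\wedge u)\mathbf n+(u\wedge\mathbf n)\mathbf n'=0$ gives
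\[
\big|\,\delta'-|\mathbf n\wedge\mathbf n'|\,|u|\,\big|\le\delta_T .
\]
Multiplying by $e^{\alpha\Phi'}$, we obtain (b) with $H=\Phi_T-\Phi'$. On $O\cap\overline T$ this function is $2E$ if $z_0$ is on a spoke, and $2\Phi$ otherwise. It is positive in $O\cap T$ by Proposition \ref{p:Phi}.

Since $H\ge0$ on $O\cap\overline T$, adding $|f_1|$ to both sides of (b) gives (c) there. On $O\cap\overline{T'}$ we exchange the roles of $T$ and $T'$.
\end{proof}

\section{Proof of Theorem \ref{t:1}}\label{s:pr1}

The statements about $\Phi$ were proved in Proposition \ref{p:Phi}. For the estimates we use two standard facts.

First \cite[Theorem 4.1.9]{Ho}, let $\psi_n$ be subharmonic in a disc and locally uniformly bounded above. Then a subsequence converges either to $\psi\equiv-\infty$ locally uniformly, or to a subharmonic $\psi$ in $L^1_{\rm loc}$. In both cases $\limsup\sup_X\psi_n\le\sup_X\psi$ for compact $X$. Second \cite[\S3.6]{Ra}, a function which is subharmonic and bounded above on the complement of a discrete subset of $\CC$ is constant.

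Take any sequence $\alpha\to\infty$ and Bloch solutions $u$ with $\sup|u|=1$. It suffices to prove \eqref{eq:up} and \eqref{eq:low} along a subsequence.

\medskip\noindent{\it Step 1: the limit of $\alpha^{-1}\log\mathcal N$ is constant.}
Cover $\CC\setminus Z$ by countably many discs from Proposition \ref{p:loc}. Since $\mathcal N\le2e^{\alpha\Phi_{\max}}$, we can pass to a diagonal subsequence along which, in every disc, $\alpha^{-1}\log|f_j|\to\psi_j$. Each $\psi_j$ is subharmonic or $\equiv-\infty$, and $\psi_j\le\Phi_{\max}$.

By (c), $\alpha^{-1}\log\mathcal N\to\max(\psi_1,\psi_2)$ in each disc. These limits therefore define a single function on $\CC\setminus Z$, which is subharmonic and bounded above, or $\equiv-\infty$. Hence it is a constant $c\ge-\infty$.

It follows that
\begin{equation}\label{eq:up2}
|u|\le e^{\alpha(\Phi+c+o(1))}
\end{equation}
uniformly on compact subsets of $\CC\setminus Z$, with the obvious meaning if $c=-\infty$. For points within $\rho/2$ of $Z$ we apply \eqref{eq:mean} and then let $\rho\to0$. Since $\Phi$ is continuous and $|u|$ is periodic, \eqref{eq:up2} holds uniformly on $\CC$. As $\sup|u|=1$, we get $c\ge-\Phi_{\max}$.

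\medskip\noindent{\it Step 2: the upper bound.}
In each disc $\psi_j\le c$. By the maximum principle, either $\psi_j\equiv c$ or $\psi_j<c$ everywhere. By (b), in $O\cap T$ exactly one of the following holds:
\begin{itemize}
\item $\psi_2\equiv c$, and $\alpha^{-1}\log|u|\to\Phi+c$ locally in measure;
\item $\psi_2<c$, and $\limsup\sup_X(\alpha^{-1}\log|u|-\Phi)<c$ for all compact $X\subset O\cap T$.
\end{itemize}
Since $T$ is connected, the same behaviour of $u$ holds throughout $T$. We call $T$ \emph{large} in the first case and \emph{small} in the second. In the same way, either $\alpha^{-1}\log\delta_T\to c-\Phi$ in measure in $T$, or $\psi_1<c$ in all discs centered in $\overline T$. In the first case we call $T$ \emph{full}. These definitions apply to every triangle.

Let $T,T'$ be neighbours, and use a disc centered on their common side. By (a), $T$ is large if and only if $T'$ is full. At least one of $T,T'$ is full, because $\max(\psi_1,\psi_2)=c$.

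Colour the triangles black and white, so that neighbours have different colours. Two triangles with a common neighbour are both large or both small. So all triangles of one colour have the same type, and at least one colour is large. A large triangle and $|u|\le1$ give $c+\Phi_{\max}\le0$. Thus $c=-\Phi_{\max}$, and \eqref{eq:up2} is \eqref{eq:up}.

\medskip\noindent{\it Step 3: the lower bound.}
We must show that both colours are large. Suppose first that $u$ is a multiple of $u^K$ or of $\mathscr Eu^K$. Then $|u|$ is invariant under $z\mapsto-\bar z$, which exchanges the colours. So all triangles are large, hence all are full, and
\begin{equation}\label{eq:ratio}
\alpha^{-1}\log(\delta_T/|u|)\to-2\Phi\quad\text{in measure in every triangle.}
\end{equation}

Now let $u$ be general, and suppose that the black triangles are small. Translations by $\Lambda$ preserve the colours. So the black triangles are small for each $L_\gamma u$, and hence for the component of $u$ of definite momentum which has the largest supremum. That supremum is at least $\frac19$. After normalizing and passing to a subsequence, we may therefore assume that $u$ has a definite momentum.

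By \eqref{eq:par}, $u$ is then pointwise parallel to $u^K$ or to $\mathscr Eu^K$. So \eqref{eq:ratio} holds for $u$. The white triangles are large, so the black ones are full. Together with \eqref{eq:ratio} this shows that the black triangles are large, a contradiction. This proves \eqref{eq:low}.\qed

\section{Proof of Theorem \ref{t:2}}\label{s:pr2}

We first show that $\mu>0$. On the edge $|V|^{\frac12}=2\lambda$. On its lower half, $\partial_{\bar z}S=-\lambda$ gives
\[
2\lambda+\partial_x\Phi=\partial_y\Im S+\partial_xE .
\]
Let $h(x)$ be the harmonic measure in $T$ of the union of the two spokes, seen from $x$. By Proposition \ref{p:Phi}(i), the integral of $\partial_xE$ over the edge is $-2\int_0^{1/2}(1-h)\,\partial_x\Im S\,dx$. Since $S$ vanishes at $0$ and $v_-$, the term $\partial_y\Im S$ contributes $2\Im S(\frac12)=2\int_0^{1/2}\partial_x\Im S\,dx$. So \eqref{eq:mu} converges, and by \eqref{eq:mono}
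\begin{equation}\label{eq:mu2}
\mu=2\int_0^{1/2}h(x)\,\partial_x\Im S(x)\,dx>0 .
\end{equation}

From now on $u=u^K(\alpha)$. We recall the theta function argument of \cite{TKV,BHZ2}. Suppose that $u$ has $N\ge1$ zeros in $\CC/\Lambda$, counted with their orders. By the Riemann--Roch theorem, for each unitary character of $\Lambda$ there are $N$ independent meromorphic functions which transform by that character and whose poles are cancelled by those zeros. Multiplying $u$ by them gives
\begin{equation}\label{eq:RR}
m(\alpha)\ge N .
\end{equation}
In particular $u$ has no zeros when $\alpha\notin\mathcal A$.

We have $u_1(z+1)=u_1(z)$, $u_2(z+1)=\omega u_2(z)$ and $\mathscr Qu=u$. Therefore
\[
\mathbf u(y):=(u_1,\,e^{i\pi/6}u_2)(\tfrac12+iy)\in\RR^2 .
\]
Rotation by $2\pi/3$ about $v_\pm$ preserves $u_1$ and multiplies $u_2$ by a non-trivial cube root of unity. So $u_2(v_\pm)=0$. For $\alpha\notin\mathcal A$, the polar angle of $\mathbf u$ therefore changes by $\pi n(\alpha)$ as we go along the edge from $v_-$ to $v_+$, where $n(\alpha)$ is an integer. The function $n$ is locally constant on $\RR\setminus\mathcal A$.

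We will use the following observation. If one component of a non-vanishing $\RR^2$-valued function has at most $l$ zeros inside an interval, then its angle changes by at most $(l+1)\pi$ there. The inequality is strict if that component is non-zero at one of the endpoints.

\begin{lemm}\label{l:wind}
As $\alpha\to\infty$ outside $\mathcal A$, $\pi n(\alpha)=\mu\alpha+o(\alpha)$.
\end{lemm}

\begin{proof}
Normalize by $\sup|u|=1$ and put $c=-\Phi_{\max}$. Let $J$ be a short closed segment of the open edge, well inside a disc $O$ from Proposition \ref{p:loc} which is centered on the edge. On $J$ we have $r=e^{i\pi/3}|r|$, so
\[
G=-e^{-i\pi/6}\big(\mathbf u_2+i|r|\mathbf u_1\big)\big(1+O(\alpha^{-1})\big).
\]
Hence the change of the angle of $\mathbf u$ along $J$ is minus that of $\arg G$, up to $O(1)$. By \eqref{eq:Xi}, $\partial_y\Im\Xi=-(2\lambda+\partial_x\Phi)$ on $J$. By \eqref{eq:G}, the change of the angle is then
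\begin{equation}\label{eq:J}
\alpha\int_J(2\lambda+\partial_x\Phi)\,dy+o(\alpha),
\end{equation}
provided that $\arg f_1$ changes by $o(\alpha)$ along $J$.

To prove this, recall from \S\ref{s:pr1} that $T$ is full. So $\alpha^{-1}\log|f_1|\to c$ in $L^1_{\rm loc}(O)$, and $|f_1|\le e^{\alpha(c+o(1))}$ locally uniformly. By the two-constants theorem there is $z_1\in J$ with $|f_1(z_1)|\ge e^{\alpha(c-o(1))}$. After multiplying $f_1$ by a unimodular constant we may assume $f_1(z_1)>0$. The holomorphic function $f_1(z)+\overline{f_1(1-\bar z)}$ equals $2\Re f_1$ on $J$. Jensen's formula at $z_1$ shows that it has $o(\alpha)$ zeros on $J$. This gives \eqref{eq:J}.

It remains to treat a segment $J_\rho$ of length $\rho$ ending at $v=v_\pm$. Use \eqref{eq:Mf} with $z_0=v$. Then
\[
y\mapsto M(\tfrac12+iy,\tfrac12-iy)\,f(\tfrac12+iy)
\]
extends $u(\frac12+iy)$ holomorphically. By \eqref{eq:up2} and $\Phi(v)=0$, this extension is bounded by $e^{\alpha(c+\epsilon(\rho)+o(1))}$ for $|y-\Im v|\le3\rho$, where $\epsilon(\rho)\to0$ as $\rho\to0$.

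On the open edge $|u|\ge\delta_T\asymp|f_1|$. So by the previous paragraph, some component of $u$ has modulus at least $e^{\alpha(c-o(1))}$ at some point of $J_\rho$. By Jensen's formula it has at most $C\alpha(\epsilon(\rho)+o(1))$ zeros on $J_\rho$, and this bounds the change of the angle there. We add the contributions \eqref{eq:J} and let $\rho\to0$.
\end{proof}

\begin{lemm}\label{l:jump}
At a real $\alpha_0\in\mathcal A$, the one-sided limits of $n$ differ by at most $m(\alpha_0)$.
\end{lemm}

\begin{proof}
The function $u(\alpha_0)$ has finitely many zeros on the closed edge. Away from them the angle of $\mathbf u$ is continuous in $\alpha$. Let $z_0$ be one of these zeros, of order $N$, and let $J$ be a short segment of the edge around it. If $z_0=v_\pm$, then $z_0$ is an endpoint of $J$.

Write $u$ as in \eqref{eq:Mf}. Then $f$ is the restriction to $w=\bar z_0$ of the holomorphic extension $M(z,w)f(z)$ of $u$. So $f$ inherits the symmetries of $u$ which fix $z_0$. In particular it defines a real vector $\mathbf f$ on $J$, in the same way that $u$ defines $\mathbf u$. On $J$ the matrix $M(z,\bar z)$ is close to $I$, and it equals $I$ at $z_0$. Hence the changes of the angles of $\mathbf u$ and $\mathbf f$ along $J$ have the same jump at $\alpha_0$. This jump is a multiple of $\pi$, since the directions at both ends of $J$ converge modulo $\pi$.

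Choose a component of $f$ which, at $\alpha_0$, vanishes at $z_0$ to order exactly $N$. By Rouch\'e's theorem it has $N$ zeros near $z_0$ when $\alpha$ is near $\alpha_0$. It stays away from $0$ at the endpoints of $J$ other than $z_0$. If at most $l$ of its zeros lie inside $J$, then both one-sided limits of the change of angle are less than $(l+1)\pi$ in absolute value. So the jump is at most $(2l+1)\pi$.

If $z_0=v_\pm$, those zeros are invariant under rotation by $2\pi/3$ about $z_0$. We can then take $l=\lfloor N/3\rfloor$, and $2l+1\le N$. If $z_0$ is on the open edge, we take $l=N$, and $2l+1\le3N$. In that case $z_0,\omega z_0,\omega^2z_0$ are three distinct zeros of order $N$ in $\CC/\Lambda$.

Summing over $z_0$, the jump of $n$ is at most the number of zeros of $u(\alpha_0)$ in $\CC/\Lambda$. The lemma now follows from \eqref{eq:RR}.
\end{proof}

Since $\mathcal A$ is discrete, $n$ is bounded on bounded sets. Lemmas \ref{l:wind} and \ref{l:jump} give
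\[
\sum_{\alpha\in\mathcal A\cap(R_1,R_2)}m(\alpha)\ \ge\ n(R_2-0)-n(R_1+0)=\frac\mu\pi(R_2-R_1)+o(R_2).
\]
Each multiplicity is finite, so there are infinitely many positive magic values. Taking $R_1=\alpha_j$ and $R_2=\alpha_{j+1}$ shows that $\alpha_{j+1}-\alpha_j=o(\alpha_{j+1})$. This proves Theorem \ref{t:2}.\qed

\end{document}
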